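\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Mainf}[Thm]{First Main Theorem}
\newtheorem{Mains}[Thm]{Second Main Theorem}
\newtheorem{Maint}[Thm]{Third Main Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Con}[Thm]{Construction}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
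\newcommand{\fc}{\mathfrak c}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\GM}{\pi_{\mathrm{GM}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Res}{\mathbf R}
\newcommand{\sh}{\mathbin{\sharp}}
\begin{document}

\title[$P$-adic uniformization of the basic locus]{$P$-adic uniformization of the basic locus\\ of arbitrary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Introduction}

Over the complex numbers, every component of a Shimura variety is a quotient of a hermitian symmetric domain by an arithmetic group. Over a $p$-adic field, a description of this kind is expected for an open part of the variety, called the basic locus. For a modular curve this is the union of the supersingular residue discs. For a Shimura curve, at a prime where its quaternion algebra ramifies, it is the whole curve.

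The second example is due to Cherednik \cite{Ch}. Drinfel'd \cite{Dr} reproved it over $\Q$ by means of a moduli problem and extended it to higher level at $p$. Varshavsky \cite{Va1,Va2} developed Cherednik's group-theoretic method. He uniformized certain unitary Shimura varieties by Drinfel'd's covers of the $p$-adic upper half-spaces, together with those automorphic vector bundles on which the center acts trivially. In his cases the basic locus is again the whole variety. His proof needs this, since it starts from a projective $p$-adic quotient and recognizes it as a Shimura variety.

Drinfel'd's method has been carried much further. Rapoport and Zink \cite{RZ} treated the PEL case. Uniformization theorems for data of Hodge and abelian type were obtained in \cite{KiW,Sh,PaR,GLX}, and the Igusa stacks of \cite{Zh,DHKZ1,KiD,DHKZ2} give another approach to them. The closest result to ours is that of Shen and Wu \cite{ShW}, who prove basic uniformization in abelian type, on the generic fiber at arbitrary level at $p$. All these works rest on families of abelian varieties. They do not reach the data of types $E_6$ and $E_7$, or the data of type $D$ that are not of abelian type. For such data, integral canonical models have been constructed at large primes \cite{BST,MY}.

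In this paper we uniformize the basic locus of every Shimura variety, at every prime and every level. We also uniformize all automorphic vector bundles over it. The proof uses no integral models.

To state the result, let $(G,X)$ be a Shimura datum with Hodge cocharacter $\mu$ and compact dual $\check X$. Let $p$ be a prime, and let $E$ be the completion of the reflex field at a place over $p$. Let $b$ be the basic element of $B(G_{\Q_p},\mu^{-1})$, let $G_b$ be the corresponding inner form of $G_{\Q_p}$, and put $J:=G_b(\Q_p)\subset G(\breve\Q_p)$. Denote by $\{M_{K_p}\}$ the tower of local Shimura varieties attached to $(G_{\Q_p},b,\mu)$, and by $\GM:M_{K_p}\to\check X_{\breve E}$ its period map.

For a neat subgroup $K=K_pK^p\subset G(\Af)$, let $S_K$ be the $\breve E$-analytic space of the canonical model, and let $S_K^b\subset S_K$ be its basic locus (see \ref{E:HT}). Let $P_K$ be the standard principal $G^c$-bundle over $S_K$. For a $G^c$-equivariant vector bundle $W$ on $\check X_E$, let $V_K(W)$ be the corresponding automorphic vector bundle.

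\begin{Main}
There exist an inner form $I$ of $G$ over $\Q$, with $I(\R)$ compact modulo center, and inner twistings
$$I_{\Q_p}\cong G_b,\qquad I_{\Af^p}\cong G_{\Af^p},$$
such that for each neat $K=K_pK^p$ there are isomorphisms of $\breve E$-analytic spaces:

a) $S_K^b\cong I(\Q)\bs[M_{K_p}\times G(\Af^p)/K^p]$;

b) $V_K(W)|_{S_K^b}\cong I(\Q)\bs[\GM^*W\times G(\Af^p)/K^p]$;

c) $P_K|_{S_K^b}\cong I(\Q)\bs[(G^c)^{an}\times M_{K_p}\times G(\Af^p)/K^p]$.

\noindent Here $I(\Q)$ acts on $M_{K_p}$, on $W$ and on $G^c$ through $J$. These isomorphisms are compatible with change of level, with the action of $G(\Af)$ and with the Weil descent data to $E$. Under c), the connection on $P_K$ corresponds to the trivial one.
\end{Main}

When $B(G_{\Q_p},\mu^{-1})$ has one element, $S_K^b=S_K$. This covers the situation of \cite{Va1,Va2}, with Drinfel'd's tower written as a local Shimura variety. In that situation b) and c) remove the restriction on the center, which was left open in \cite{Va1}.

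We run Cherednik's method in the opposite direction, starting from the Shimura variety. The Hodge--Tate period map turns the basic locus into a space $Y$ over the period domain $\Omega\subset\check X$. We show that over compact subsets of $\Omega$ it is a limit of finite \'etale covers. If $G$ is quasi-split at $p$, then $\Omega$ contains so many complete rational curves that every such cover is constant. The general case reduces to this one by a totally real base change. Thus $Y\cong\Omega\times\Sigma$ for a profinite set $\Sigma$ with an action of $J\times G(\Af^p)$.

It remains to determine $\Sigma$. After another base change, each element of a stabilizer acquires a fixed point on $\Omega$. The complex uniformization then shows that its characteristic polynomials are rational, and this produces the group $I$. Counting the fixed points of one elliptic element in two ways shows that there is a single orbit and that the stabilizer is as large as possible. This count replaces the volume computation of \cite{Va1}, which is unavailable when the basic locus is not compact.

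Several ideas are borrowed. The use of elliptic elements and of traces comes from Ihara, Cherednik and Varshavsky. The base change is the construction of Piatetski-Shapiro used in \cite{Bo,DLLZ}. The decomposition $Y\cong\Omega\times\Sigma$ is the basic-locus part of Scholze's fiber product conjecture (see \cite{Zh}), and its passage to subdata is in the spirit of \cite{KiD}. Lemma \ref{L:unr} is a case of the criteria of \cite{KS,GY}. Proposition \ref{P:rank} is a pointwise form of the dimension formula for Newton strata \cite{CS,CFS}, which is used in \cite{GL} to prove that $\Omega$ is connected.

Section 1 contains the constructions and the results that we quote. Section 2 proves the decomposition of $Y$. Section 3 determines $\Sigma$ and the Weil group action on it, and Section 4 treats the bundles. Our theorem concerns generic fibers only: we prove nothing about integral models or about the other Newton strata.

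\medskip
\centerline{\bf Notation and conventions}

1) A Shimura datum satisfies the three axioms of \cite[2.1.1]{De} and no others. We put $d:=\dim X$. The center of $G$ is $Z$, and $\bar Z$ is the closure of $Z(\Q)$ in $Z(\Af)$. The group $G^c$ is the quotient of $G$ by the smallest central torus $Z_s$ such that $Z^0/Z_s$ has the same split rank over $\Q$ and $\R$. The index $\ad$ refers to the adjoint datum.

2) We put $C:=\CC_p$ and fix an isomorphism $C\cong\CC$ that induces the given place of the reflex field. The completed maximal unramified extension of $E$ is $\breve E$, and $W_E$ is the Weil group.

3) Analytic spaces are those of Berkovich, and we identify them with their diamonds. Limits and quotients are formed as v-sheaves. A {\em compact domain} is a compact strictly analytic domain. Smoothness and \'etaleness are meant as in rigid geometry.

4) The {\em rank} $\rk(x)$ of a point of a $C$-analytic space is the transcendence degree of the residue field of $\mathcal H(x)$ over that of $C$, plus the rational rank of $|\mathcal H(x)^\times|/|C^\times|$. Rank is additive in towers, and it is unchanged by completed algebraic closure and by tilting. On a smooth space it is at most the dimension, with equality on a dense set.

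5) We write $c:G\to\fc$ for the quotient by conjugation. Inner forms of $G$ have the same quotient. An element is {\em strongly regular} if the centralizer of its image in the adjoint group is a maximal torus.

6) Groups act on the left. In particular, $g\in G(\Af)$ acts on the Shimura variety by $[h,a]\mapsto[h,ag^{-1}]$.

\tableofcontents

\section{Basic definitions and constructions}

\subsection{Local Shimura varieties}

\begin{Emp}\label{E:loc}
We recall some facts from \cite[Lectures 19, 22--24]{SW} and \cite[Ch. II, III]{FS}, with signs as in \cite[\S2]{KiD}. Over an algebraically closed field, $G$-bundles on the Fargues--Fontaine curve are classified by $B(G_{\Q_p})$. The semistable ones correspond to the basic classes and are determined by their Kottwitz invariants. The minuscule modifications of a bundle at the point $\infty$, of a given type, form a flag variety of its fiber at $\infty$.

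Let $\cH$ be the flag variety of those modifications of the trivial bundle $\cE_1$ whose type is prescribed by $\mu$. Let $\cF\cong\check X_{\breve E}$ be the flag variety of modifications of $\cE_b$ of the inverse type. The loci where the modified bundle is semistable are open subsets $\cH^b\subset\cH$ and $\Omega\subset\cF$.

Let $M$ be the space of modifications $\cE_1\dashrightarrow\cE_b$ of the first type. The group $G(\Q_p)\times J$ acts on it, and there are equivariant maps
$$\cH^b\xleftarrow{\ \HT\ }M\xrightarrow{\ \GM\ }\Omega .$$
The map $\HT$ is a $J$-torsor and $\GM$ is a $G(\Q_p)$-torsor. The quotient $M_{K_p}:=K_p\bs M$ is an analytic space, \'etale over $\Omega$. The Frobenius structure of $\cE_b$ gives Weil descent data on $M$, on $\cF$ and on the fiber of $\cE_b$ at $\infty$ (see \cite[\S3.1]{PaR}). They commute with $G(\Q_p)\times J$.

Let $T$ be a maximal torus of $G_{\Q_p}$ (resp. of $G_b$). The $T$-fixed points of $\cH(C)$ (resp. of $\cF(C)$) correspond bijectively to the cocharacters $\lambda$ of $T_C$ conjugate to $\mu$. We denote them by $y(\lambda)$ (resp. $x(\lambda)$).
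\end{Emp}

\begin{Lem}\label{L:cm}
Suppose that the Galois average of $\lambda$ is central, as is automatic when $T$ is elliptic. Then $y(\lambda)\in\cH^b$ (resp. $x(\lambda)\in\Omega$). In the second case, for each $m\in M(C)$ over $x(\lambda)$ there is an embedding $\kappa:T\to G_{\Q_p}$ such that $c\circ\kappa=c$, $\HT(m)=y(\kappa\lambda)$, and $(\kappa(j),j)m=m$ for all $j\in T(\Q_p)$.
\end{Lem}

\begin{proof}
The modified bundle is the twist of $\cE_1$ (resp. $\cE_b$) by a $T$-bundle whose Newton point is, up to sign, the average of $\lambda$. Hence it is semistable. In the second case $T$ acts on the modified bundle, which $m$ identifies with $\cE_1$. This gives $\kappa$, and $\kappa$ is defined over $\Q_p$ because the curve has no global functions other than $\Q_p$. Away from $\infty$ the modification conjugates $\kappa(j)$ into $j$, whence the remaining assertions.
\end{proof}

\subsection{The period maps of a Shimura variety}

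\begin{Emp}\label{E:dR}
Put $S:=\varprojlim S_K$. By \cite[2.1.10]{De},
$$S(C)=G(\Q)\bs[X\times G(\Af)]/\bar Z .$$
The bundle $P_K$ carries a flat connection and an equivariant map $\varpi:P_K\to\check X$ (see \cite[III]{Mi}). Since $X$ is open in $\check X$, the differential of $\varpi$ is an isomorphism on horizontal subspaces.

Each representation $V$ of $G^c$ gives a $p$-adic local system $\mathbb V$ on the canonical model, and $\mathbb V$ is de Rham \cite[Thm. 1.2]{LZ}. By \cite[Thm. 5.3.1]{DLLZ}, the filtered flat bundle $\mathcal V=D_{dR}(\mathbb V)$ is the one attached to $V$ by $P_K$. This identification is compatible with tensor products, Hecke operators and morphisms of Shimura data. We give $P_K$ the resulting canonical model over $E$.
\end{Emp}

\begin{Emp}\label{E:HT}
The sheaf $\mathbb M_0(V):=(\mathcal V\otimes\cO\mathbb B^+_{dR})^{\nabla=0}$ is a lattice in $\mathbb V\otimes\mathbb B_{dR}$. Its reduction is $\mathcal V\otimes\widehat{\cO}$, on which $\mathbb V\otimes\mathbb B^+_{dR}$ induces the Hodge filtration \cite[\S7]{Sc}. Over $S$ the local systems are trivial, so these lattices define the Hodge--Tate period map $\HT:S\to\cH$ (see \cite[\S2.6]{PaR}, \cite[\S\S3--4]{KiD}).

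This map is defined over $E$, is $G(\Q_p)$-equivariant and $G(\Af^p)$-invariant, and is functorial in the datum. The {\em basic locus} is $S^b:=\HT^{-1}(\cH^b)$, and $S^b_K$ is its image in $S_K$.

If $h\in X$ factors through a maximal torus $T\subset G$ defined over $\Q$, then functoriality gives
$$\HT([h,a])=a_p^{-1}y(\mu_h).$$
By weak approximation we can choose $(T,h)$ with $T_{\Q_p}$ elliptic. Hence $S^b\neq\varnothing$, by Lemma \ref{L:cm}.
\end{Emp}

\begin{Lem}\label{L:rec}
Let $(T,h)$ be as above, with $y(\mu_h)\in\cH^b$, and let $w\in W_E$ fix $\mu_h$. Then there is $r\in T(\Q_p)$ such that $w$ acts as $r$ both on the point $[h,1]$ and on the fiber of $M$ over $y(\mu_h)$.
\end{Lem}

\begin{proof}
Let $E_h$ be the field of definition of $\mu_h$ over $E$. By the definition of the canonical model, $w$ acts on $[h,1]$ through the composite of the local Artin map of $E_h$ with the norm of $\mu_h^{\pm1}$.

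The fiber of $M$ is induced from the local Shimura variety of $(T_{\Q_p},\mu_h)$. By functoriality, the computation of the Weil action on the latter reduces to the torus $\Res_{E_h/\Q_p}\GG_m$. There it is the Lubin--Tate torsor \cite[II.2.1]{FS}, which gives the same formula. The two signs are universal. They agree because, by the definition of $\HT$, the two characters have the same Hodge--Tate weights. (Compare the case of tori in \cite{DHKZ2} and \cite[\S4]{RW}.)
\end{proof}

\subsection{The main construction}

\begin{Con}\label{C:Y}
Put $A:=J\times G(\Af^p)$ and $\wt S:=S^b\times_{\cH^b}M$. The group $G(\Q_p)$ acts on $\wt S$ diagonally, $J$ acts through $M$, and $G(\Af^p)$ acts through $S^b$. Set
$$Y:=G(\Q_p)\bs\wt S .$$
We obtain an $A$-equivariant map $Y\to\Omega$, with a Weil descent datum, such that
$$Y\times_\Omega M=\wt S,\qquad J\bs\wt S=S^b .$$
A point $m\in M(C)$ identifies the fiber of $Y$ over $\GM(m)$ with the fiber of $S(C)$ over $\HT(m)$. If $(g_p,j)m=m$, then $(j,g^p)\in A$ acts on this fiber as the Hecke operator $(g_p,g^p)$. In particular, $Z(\Af)\subset A$ acts on it by Hecke operators.
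\end{Con}

\begin{Lem}\label{L:iota}
There is a $K$-invariant, $J$-equivariant map $\iota:\wt S\to P_K$ over $S_K$ with $\varpi\circ\iota=\GM$. It has the following properties.

a) If $D$ is a smooth space over a finite extension of $\breve E$, then for each morphism $\tau:D\to K\bs\wt S$ the map $\iota\circ\tau$ is horizontal.

b) If $G$ is adjoint, then the $J$-torsor $K\bs\wt S\to S_K^b$ has finite monodromy at each classical point.
\end{Lem}

\begin{proof}
Over $\wt S$ the lattice $\mathbb M_0(V)$ is identified with the completed stalk of $\cE_b(V)$ at $\infty$, that is, with $V\otimes\mathbb B^+_{dR}$. Reducing, we identify the pull-back of $P_K$ with the fiber of $\cE_b$ at $\infty$, which is the trivial $G^c$-torsor. This defines $\iota$, and $\varpi\circ\iota=\GM$ by \ref{E:HT}.

a) The map $\tau$ identifies the pull-back of $\mathbb M_0(V)$ with the corresponding sheaf for the trivial connection. The functor from flat bundles to $\mathbb B_{dR}^+$-local systems is fully faithful \cite[Thm. 7.6]{Sc}. Hence this identification comes from a horizontal trivialization, and its reduction is $\iota\circ\tau$.

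b) At a classical point, $\iota$ shows that the Galois representation on $\mathrm{Lie}\,J$ becomes trivial after tensoring with $C$. The base field has algebraically closed residue field, so the image is finite by Sen's theorem \cite{Sen}.
\end{proof}

\subsection{Totally real base change}

\begin{Emp}\label{E:bc}
Let $F$ be a totally real Galois extension of $\Q$. By Krasner's lemma we can choose $F$ so that its completions over $p$ contain any given finite Galois extension of $\Q_p$. Put $G':=\Res_{F/\Q}G_F$, and let $X'$ be the conjugacy class containing the diagonal image of $X$. Then $(G',X')$ is a Shimura datum, and we mark the objects attached to it by a prime. The image of $b$ is basic, so we get equivariant maps $M\to M'$, $\Omega\to\Omega'$ and $Y\to Y'$.
\end{Emp}

\begin{Lem}\label{L:inj}
a) For each inner form $H$ of $G$ we have $H(\Af)\cap H(F)\bar Z'=H(\Q)\bar Z$.

b) The map $S(C)\to S'(C)$ is injective.
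\end{Lem}

\begin{proof}
a) By Chevalley's theorem (see \cite[2.0.10]{De}), $\bar Z'/Z(F)\cong U\otimes(\widehat\Z/\Z)$ for a finitely generated group of units $U$. So this quotient is uniquely divisible. Suppose $\delta z\in H(\Af)$, with $\delta\in H(F)$ and $z\in\bar Z'$. Then the class of $z$ in the quotient is $\Gal(F/\Q)$-invariant, hence a norm. The norm maps $\bar Z'$ into $\bar Z$, so we may assume $z\in\bar Z$. Then $\delta\in H(F)\cap H(\Af)=H(\Q)$.

b) Suppose $h_2=\delta h_1$ and $a_2=\delta a_1z$, with $\delta\in G(F)$ and $z\in\bar Z'$. By a), $\delta z=\delta_0z_0$ with $\delta_0\in G(\Q)$ and $z_0\in\bar Z$. As $\delta_0^{-1}\delta$ is central, $[h_1,a_1]=[h_2,a_2]$.
\end{proof}

\begin{Lem}\label{L:avg}
Let $T\subset G_b$ be a maximal torus, and let $w\in W_E$. For a suitable $F$, the torus $T':=\Res_{F\otimes\Q_p/\Q_p}T$ of $G'_b$ has a cocharacter $\lambda'$, conjugate to $\mu'$, which is fixed by $w$ and has central Galois average.
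\end{Lem}

\begin{proof}
Let $N$ be the order of the Weyl group of $G$. Let $L_0$ be a finite Galois extension of $\Q_p$ that splits $T$ and contains $E$ and the $N$-th roots of unity. Choose $F$ so that each completion $L$ over $p$ contains an extension of $L_0$ with group $(\Z/N)^2$. We treat each $L$ separately.

A cocharacter of $\Res_{L/\Q_p}T_L$ of the required class can be written as $(\tau\nu_\tau)_{\tau\in\Gal(L/\Q_p)}$, where $\nu_\tau$ lies in the Weyl orbit $\tau^{-1}\{\mu\}$ in $X_*(T)$. It is fixed by $w$ if $\nu_{w\tau}=\nu_\tau$ for all $\tau$. Its Galois average is central if $\sum\nu_\tau$ is central.

Put $H:=\langle w\rangle\Gal(L/L_0)$. The orbit $\tau^{-1}\{\mu\}$ is constant on each coset $H\tau$. The number of $\langle w\rangle$-cosets in $H\tau$ is the index of a cyclic subgroup of $\Gal(L/L_0)$, so it is divisible by $N$. We can therefore distribute the elements of the Weyl orbit evenly among these cosets. The sum is then Weyl invariant, hence central.
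\end{proof}

\subsection{Properness}

\begin{Lem}\label{L:nil}
Let $G$ be adjoint, and let $y$ be a geometric point of $\cH^b$. Then the nilradical $\fn_y$ of the parabolic subalgebra fixing $y$ contains no non-zero element of $\fg(\Q_p)$.
\end{Lem}

\begin{proof}
Let $N$ be such an element. Complete it to an $\mathfrak{sl}_2$-triple over $\Q_p$. Let $\fg_{\geq i}$ be the corresponding filtration of $\fg$, and let $Q$ be the parabolic subgroup that preserves it.

Choose a maximal torus $T\subset Q$ that fixes $y$. Let $\nu$ be its minuscule cocharacter with $\fn_y$ as the space of weight $1$. Conjugating by the unipotent radical of $Q$, we obtain a triple $(N_0,H,N_0^-)$ with $H\in\mathrm{Lie}\,T$. Here $N_0$ is the component of $N$ of $H$-weight $2$, so $N_0\in\fn_y$. For the Killing form we get
$$(H,\nu)=([N_0,N_0^-],\nu)=([\nu,N_0],N_0^-)=(N_0,N_0^-)>0 .$$

Lift $T$ to a torus of $Q$ over $B^+_{dR}$. The modification at $y$ is then given by $\nu$, and it enlarges the lattice of $\fg$ along $\fn_y$. Hence $\fg_{\geq i}$ defines a subbundle of the modified adjoint bundle of degree $\sum_{\alpha(H)\geq i}\langle\alpha,\nu\rangle$. The sum of these degrees over all $i$ is $(H,\nu)>0$. This is impossible, since the adjoint bundle is semistable of degree $0$.
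\end{proof}

\begin{Prop}\label{P:proper}
Let $G$ be adjoint, and let $K^p$ be neat. Then the maps $K^p\bs S^b\to\cH^b$ and $K\bs\wt S\to M_{K_p}$ are proper.
\end{Prop}

\begin{proof}
It suffices to treat the first map. It is partially proper, so only quasi-compactness is at issue.

Fix a smooth projective toroidal compactification of $S_K$. Let $\bar S$ be the limit, over $C$, of its normalizations in the higher levels at $p$. By \cite[\S4]{RC} (see also \cite[4.4.38]{BP}), the Hodge--Tate filtration $\fn_y\subset\mathfrak p_y\subset\fg$ of the adjoint local system extends to $\bar S$. It defines a continuous extension $|\bar S|\to|\cH|$ of $\HT$. Its graded pieces are $K_p$-equivariantly pulled back from vector bundles on the compactification of $S_K$.

Let $s$ be a geometric point of the boundary of $\bar S$, with image $y$. Its inertia group in $K_p$ contains the monodromy $u$ around a boundary divisor, which is a non-trivial unipotent element. Since $u$ acts trivially on the fibers at $s$ of the graded pieces, $\log u\in\fn_y$. By Lemma \ref{L:nil}, $y\notin\cH^b$.

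Thus the preimage of a compact subset of $\cH^b$ is closed in the quasi-compact space $|\bar S|$ and avoids the boundary. The assertion follows.
\end{proof}

\section{First Main Theorem}

\subsection{Statement}

\begin{Mainf}\label{M:1}
There is a non-empty profinite set $\Sigma$ with a continuous action of $A$, and an $A$-equivariant isomorphism $Y_C\cong\Omega_C\times\Sigma$ over $\Omega_C$. The space $\Omega_C$ is connected, and the maps $\Sigma\to\Sigma'$ given by \ref{E:bc} are injective.

If $G$ is adjoint, then every sufficiently small compact open subgroup of $A$ acts freely on $\Sigma$, with finitely many orbits.
\end{Mainf}

\begin{Def}
A map to an analytic space $V$ is a {\em profinite cover} if, over each compact domain $U\subset V$, it is a cofiltered limit of finite \'etale covers.
\end{Def}

Over a connected compact domain $U$, such a cover is the same as a profinite set with a continuous action of $\pi_1(U)$. Maps into a profinite cover have the usual uniqueness property: two lifts of a map from a family of polydiscs are equal if they agree along the zero section.

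\subsection{Local structure of $Y$}

\begin{Lem}\label{L:unr}
Let $L$ be a finite extension of $\breve E$. Let $D$ be a connected finite \'etale Galois cover of the closed unit polydisc over $L$, which splits completely over every classical point. Then $D$ splits over the open unit polydisc.
\end{Lem}

\begin{proof}
A section through a rational point over the origin is unique, so we may enlarge $L$. Put $R:=\cO_L\langle t_1,\dots,t_n\rangle$, and let $R'$ be its integral closure in $\cO(D)$. By the reduced fiber theorem \cite{BLR}, we may assume that $R'/\pi$ is reduced, where $\pi$ is a uniformizer.

Let $k$ be the residue field. Choose $\bar x\in\mathbb A^n(k)$ such that $R'/\pi$ is smooth at all points $\bar y$ over $\bar x$. The lifts of $\bar x$ to $\cO_L/\pi^2$ form an $n$-dimensional affine space over $k$. By hypothesis, each of them comes from a lift of one of the finitely many $\bar y$. The lifts of a given $\bar y$ map onto an affine subspace, whose direction is the image of the tangent map at $\bar y$. As $k$ is infinite, one of these tangent maps is surjective.

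Since the cover is Galois, $R'$ is \'etale over $R$ at all points over $\bar x$. Hence it is \'etale in codimension one, and therefore everywhere, by purity of the branch locus. It splits over the strictly henselian ring $\cO_L[[t_1,\dots,t_n]]$.
\end{proof}

\begin{Emp}\label{E:Gn}
Let $G$ be adjoint. Choose a lattice $\Lambda\subset\mathrm{Lie}\,J$ with $[\Lambda,\Lambda]\subset p^2\Lambda$, small enough for the exponential to converge. Let $\GG_n\subset G_b^{an}$ be the affinoid group $\exp(p^n\Lambda\otimes\cO)$, and put $J_n:=\GG_n(\Q_p)$. Each $\GG_n$ is a polydisc and is normal in $\GG_0$. Each $J_n$ is torsion-free. Over $\breve E$ we view $\GG_n$ as a subgroup of $G^{an}$.

Derivations of affinoid algebras are bounded. Therefore an action of $\fg$ by vector fields on a compact separated smooth space integrates, by the exponential series, to an action of $\GG_n$ for all large $n$.
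\end{Emp}

\begin{Prop}\label{P:local}
Let $G$ be adjoint, let $K^p$ be neat, and let $U_0\subset\Omega$ be a compact domain. Put $Y_0:=(K^p\bs Y)|_{U_0}$. For all large $i$, the action of $\GG_i$ on $\cF$ preserves $U_0$ and lifts to an action $*$ on $Y_0$. The formula
$$j\sh y:=j^{-1}*(jy)$$
defines a free action of $J_i$ on $Y_0$ over $U_0$, whose quotient is finite \'etale over $U_0$.
\end{Prop}

\begin{proof}
Choose a compact domain $U\subset M_{K_p}$ that maps onto $U_0$. Put $\cT:=Y_0\times_{U_0}U\subset K\bs\wt S$. By Proposition \ref{P:proper}, the map $f:\cT\to U$ is proper. We first prove the assertions for $f$.

{\bf Step 1.} Since $U$ is \'etale over $\cF$, the action of $\GG_r$ on $\cF$ lifts to $U$ for large $r$. For large $r$ it restricts on $J_r$ to the given action, because the two actions agree after projection to $\cF$. Fix such an $r$.

The map $G^{an}\times(K\bs\wt S)\to P_K|_{S^b_K}$, $(g,t)\mapsto g\iota(t)$, is a $J$-torsor. Hence, for $i\geq r$,
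$$Q_i:=\GG_i\cdot\iota(\cT)\cong J_i\bs(\GG_i\times\cT)$$
is a compact domain in $P_K$, and $\iota$ identifies $\cT$ with $\bigcap Q_i$. The map $q:Q_r\to U$, $g\iota(t)\mapsto gf(t)$, lifts $\varpi$ and is therefore smooth.

{\bf Step 2.} By \ref{E:dR}, the vector field on $\cF$ given by $\xi\in\fg$ lifts uniquely to a horizontal vector field on $P_K$. Since the connection is flat, these lifts form an action of $\fg$. For large $n>r$ it integrates to an action $*$ of $\GG_{n-1}$ on $Q_r$. Its orbits are horizontal, the map $q$ is equivariant for it, and
$$h(g*u)=(hgh^{-1})*(hu)\qquad(h\in\GG_r,\ g\in\GG_{n-1},\ u\in Q_r).$$
It follows that $g\sh u:=g^{-1}*(gu)$ is another action of $\GG_{n-1}$, and that it preserves the fibers of $q$.

The vector field of $\xi$ for $\sh$ is the difference of the vertical and the horizontal fields of $\xi$. Thus $\fg$ maps injectively into the tangent spaces of the fibers of $q$, hence isomorphically by dimension. By the inverse function theorem we may enlarge $n$ so that
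$$\GG_n\times Q_r\to Q_r\times_UQ_r,\qquad(g,u)\mapsto(g\sh u,u),$$
is an open immersion.

{\bf Step 3.} We claim that the action $*$ of $\GG_n$ preserves every $Q_i$, and hence $\cT$. An inclusion of compact domains can be checked on classical points. By Lemma \ref{L:iota} b), and since $J_r$ is torsion-free, the $J_r$-torsor $\cT\to J_r\bs\cT$ is trivial at every classical point. So a classical point of $Q_i$, with values in $L$, has the form $h\iota(t)$ with $h\in\GG_i(L)$ and $t\in\cT(L)$. As $h$ normalizes $\GG_n$, it suffices to show that $\GG_n*\iota(t)\subset\iota(\cT)$.

Let $\varphi:\GG_{n-1}\to J_r\bs\cT$ be the projection of the orbit map $g\mapsto g*\iota(t)$. The torsor $\varphi^*\cT$ is trivial at all classical points of the polydisc $\GG_{n-1}$. Applying Lemma \ref{L:unr} to its finite quotients, we get a section $\tau$ over $\GG_n$ with $\tau(1)=t$. By Lemma \ref{L:iota} a), $\iota\circ\tau$ is a horizontal section of $\varphi^*P_K$. So is the orbit map, and the two agree at $1$. Therefore they are equal, which proves the claim.

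{\bf Step 4.} Let $i\geq n$. By Step 3 we have $Q_i=\GG_i\sh\iota(\cT)$, and $g\sh\iota(t)$ lies in $\iota(\cT)$ exactly when $g\in J_i$. Thus $\sh$ gives a free action of $J_i$ on $\cT$ over $U$, and its quotient $U_i$ is also the quotient of $Q_i$ by the action $\sh$ of $\GG_i$.

By the first description, $U_i$ is proper over $U$. By the second, it is the quotient of a smooth $U$-space by an open equivalence relation. A smooth map has \'etale local sections through any non-empty open subset of a geometric fiber. These sections give open immersions that cover $U_i$ after an \'etale base change. So $U_i$ is \'etale over $U$, hence finite \'etale. In particular, $\cT=\varprojlim U_i$ is a profinite cover of $U$.

{\bf Step 5.} The group $\GG_i$ preserves $U_0$ and acts diagonally on $U\times_{U_0}U$. The two pull-backs of $*$ lift this action to the same profinite cover, so they coincide. Hence $*$ descends to $Y_0$, and so does $\sh$. The remaining assertions can be checked after the base change $U\to U_0$.
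\end{proof}

\begin{Cor}\label{C:pro}
For every $G$, the map $Y\to\Omega$ is a profinite cover.
\end{Cor}

\begin{proof}
Let $K_Z\subset Z(\Q_p)$ and $K^p\subset G(\Af^p)$ be small compact open subgroups. Let $K^p_\ad$ be a neat subgroup containing the image of $K^p$. Choose $K_p$ with $K_p\cap Z(\Q_p)=K_Z$. Its image $K_{p,\ad}\cong K_p/K_Z$ is open in $G_\ad(\Q_p)$.

The map $K_ZK^p\bs S\to K^p_\ad\bs S_\ad$ is $G(\Q_p)$-equivariant. It is finite \'etale, being the base change of $S_K\to S_{\ad,K_\ad}$. Construction \ref{C:Y} turns it into a finite \'etale cover of $K^p_\ad\bs Y_\ad$, and $Y$ is the limit of these covers. By Proposition \ref{P:local}, $K^p_\ad\bs Y_\ad$ is a profinite cover of $\Omega$, and the assertion follows.
\end{proof}

\subsection{Rational curves}

In this subsection the base field is algebraically closed, and smooth spaces have no boundary.

\begin{Lem}\label{L:conn}
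Let $D$ be a connected smooth space of dimension $n$. Then every open subset $V\subset D$ that contains all points of rank $n$ is connected.
\end{Lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Suppose that $V=V_1\sqcup V_2$ with both parts open and non-empty. Since $V$ is dense, some point $x$ lies in the closure of both.

By \cite[Thm. 3.7.2]{Be}, $x$ has an \'etale neighborhood with a smooth map onto a connected smooth space $D_1$ of dimension $n-1$, whose geometric fibers are connected curves. Pull $V_1$ and $V_2$ back to this neighborhood and take their images in $D_1$. These images are open and non-empty.

Consider the fiber over a point of rank $n-1$. Its points of types 2 and 3 have rank $n$, and they form a connected dense subset. Hence the fiber meets exactly one of the $V_i$. So the two images cover all points of rank $n-1$ and have no such point in common. Being open, they are disjoint. This contradicts the induction hypothesis.
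\end{proof}

\begin{Prop}\label{P:simply}
Let $V\subset\cF_C$ be an open subset that contains all points of rank $\geq d-1$. Then every profinite cover of $V$ is constant.
\end{Prop}

\begin{proof}
Identify a big cell of $\cF_C$ with $\mathbb A^d$. The rational map $\mathbb A^d\times\PP^1\dashrightarrow\cF_C$, $(\beta,t)\mapsto t\beta$, is defined outside a subset of codimension two. So it is a morphism $e:B\times\PP^1\to\cF_C$ for some dense Zariski open $B\subset\mathbb A^d$.

Choose a point $g\in G^{an}_C$ of rank $\dim G$, and let $C'$ be the completed algebraic closure of $\mathcal H(g)$. Let $B_0\subset B_{C'}^{an}$ be the set of $\beta$ for which the whole curve $g\,e(\beta\times\PP^1)$ lies in $V_{C'}$. It is open, since $\PP^1$ is proper.

We claim that $B_0$ contains every point $\beta$ of rank $d$ over $C'$. A point of $\beta\times\PP^1$ gives a point of $G\times B\times\PP^1$ of rank $\geq\dim G+d$ over $C$. The fibers of the map $(g,\beta,t)\mapsto g\,e(\beta,t)$ have dimension $\dim G+1$. So the image point has rank $\geq d-1$ and lies in $V$.

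Now let $Y$ be a profinite cover of $V$, and pull it back to $B_0\times\PP^1$. For a compact domain $B_1\subset B_0$, the image of $B_1\times\PP^1$ is compact, and every finite \'etale cover of $B_1\times\PP^1$ comes from $B_1$. Hence the restrictions of the pull-back to $t=0$ and to $t=1$ are canonically isomorphic. The map to $V_{C'}$ is constant at $t=0$, and at $t=1$ it is the inclusion of $gB_0$. Thus $Y_{C'}$ is constant over $gB_0$, an open set containing all points of rank $d$ of $\cF_{C'}$.

Let $U\subset V$ be a connected, relatively compact open subset. Over $U$ write $Y$ as a limit of finite \'etale quotients, and let $D$ be a connected component of one of them. The space $D_{C'}$ is connected and splits over $U_{C'}\cap gB_0$. By Lemma \ref{L:conn}, its restriction to this set is still connected. Hence $D$ has degree one, and $Y$ is constant over $U$. Such sets $U$ exhaust the connected space $V$.
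\end{proof}

\subsection{The complement of $\Omega$}

\begin{Prop}\label{P:rank}
Each point $z\in\cF_C\smallsetminus\Omega_C$ has rank at most $d-1$. If $G_{\Q_p}$ is quasi-split, then it has rank at most $d-2$.
\end{Prop}

\begin{proof}
We may assume that $G$ is adjoint. Let $C_1$ be the completed algebraic closure of $\mathcal H(z)$. The modification $\cE_z$ of $\cE_b$ is not semistable and has trivial Kottwitz invariant. Choose a bundle $\cE$ over $C$ and an isomorphism $\beta:\cE_{C_1}\to\cE_z$.

Let $\mathcal N\subset\ad\,\cE$ be the part of positive slopes. Its degree is $e=\langle2\rho,\nu\rangle\geq1$, where $\nu$ is the dominant Newton point of $\cE$. Since $\mu$ is minuscule, $\ad\,\cE_z\subset(\ad\,\cE_b)(\infty)$, so the slopes of $\mathcal N$ lie in $(0,1]$. By \cite[Prop. II.2.5]{FS}, its sections form a perfectoid open ball of dimension $e$. Choose a section $u$ of rank $e$ over $C_1$, defined over an algebraically closed field $C_2\supset C_1$.

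Consider the modification
$$\alpha:\cE\xrightarrow{\ \exp u\ }\cE\xrightarrow{\ \beta\ }\cE_z\dashrightarrow\cE_b$$
over $C_2$. It defines a $C_2$-point of a $d$-dimensional flag variety of $\cE$ over $C$. This point is defined over a complete algebraically closed subfield $C_3\subset C_2$ of rank $\leq d$ over $C$.

The modification of $\cE$ at this point is isomorphic to $\cE_b$ over $C_3$. All such isomorphisms over $C_2$ are defined over $C_3$, since they form a $J$-torsor. So $\alpha$ is defined over $C_3$. Then so is $z$, that is, $C_1\subset C_3$. Hence $\beta$ and $u$ are defined over $C_3$ as well. It follows that $\rk(z)+e\leq d$.

Suppose now that $G_{\Q_p}$ is quasi-split. The class of $\cE$ comes from a basic class of a proper standard Levi subgroup \cite{Ko}. Since its Kottwitz invariant in $G$ vanishes, its invariant in the Levi subgroup is an integral combination of the simple coroots outside that subgroup. For a simple root $\alpha$, let $\wt\omega_\alpha$ be the sum of the Galois orbit of its fundamental weight. Then $\langle\wt\omega_\alpha,\nu\rangle\in\Z$ whenever $\langle\alpha,\nu\rangle>0$. As $\nu$ is dominant, all the numbers $\langle\wt\omega_\alpha,\nu\rangle$ are non-negative, and they are positive for these $\alpha$. Finally $2\rho=2\sum\wt\omega_\alpha$, where the sum is over the Galois orbits. Therefore $e\geq2$.
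\end{proof}

\subsection{Completion of the proof}

We now prove Theorem \ref{M:1}. The space $\Omega_C$ is connected, by Proposition \ref{P:rank} and Lemma \ref{L:conn}. Choose $F$ as in \ref{E:bc} such that $G'_{\Q_p}$ is quasi-split. By Corollary \ref{C:pro} and Propositions \ref{P:simply} and \ref{P:rank}, we have $Y'_C=\Omega'_C\times\Sigma'$.

We thus get a map $Y_C\to\Omega_C\times\Sigma'$ of profinite covers of $\Omega_C$. By Construction \ref{C:Y} and Lemma \ref{L:inj}, it is injective on the fiber over a point $x\in\Omega(C)$. Hence $\pi_1(U,x)$ acts trivially on $Y_x$ for every connected compact domain $U\ni x$. Therefore $Y_C=\Omega_C\times\Sigma$, where $\Sigma=\pi_0(Y_C)$.

This decomposition is canonical, hence equivariant. The set $\Sigma$ is non-empty by \ref{E:HT}. The map $\Sigma\to\Sigma'$ is injective for every $F$, by Lemma \ref{L:inj}.

Finally, let $G$ be adjoint. By uniqueness of lifts, the action $*$ is the action on the factor $\Omega$. So $\sh$ is the action of $J_i$ on $K^p\bs\Sigma$. A neat $K^p$ acts freely on $\Sigma$, and the last assertion follows from Proposition \ref{P:local}. \qed

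\section{Theorem on the $p$-adic uniformization}

\subsection{Statement and fixed points}

\begin{Mains}\label{M:2}
There exist an inner form $I$ of $G$, with $I(\R)$ compact modulo center, and an identification $I(\Af)=A$ given by inner twistings, such that $\Sigma\cong A/I(\Q)\bar Z$.
\end{Mains}

\begin{Prop}\label{P:fix}
Suppose that $\gamma=(j,g^p)\in A$ fixes a point of $\Sigma$, and that $j$ is semisimple. Then for a suitable $F$ there exist $\delta\in G(F)$, fixing a point of $X'$, and $z\in\bar Z'$ such that $c(\gamma)=c(\delta z)$ in $\fc(\Af\otimes F)$.
\end{Prop}

\begin{proof}
Apply Lemma \ref{L:avg} to a maximal torus containing $j$, with $w=1$. By Lemma \ref{L:cm} we get $m'\in M'(C)$ and $g_p\in G'(\Q_p)$ with $(g_p,j)m'=m'$ and $c(g_p)=c(j)$.

The element $\gamma$ fixes a point of $\Sigma'$. So, by Construction \ref{C:Y}, the Hecke operator $g=(g_p,g^p)$ fixes a point $[h,a]\in S'(C)$. This means that $aga^{-1}=\delta z$, with $\delta\in G'(\Q)$, $\delta h=h$ and $z\in\bar Z'$.
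\end{proof}

\subsection{Proof of arithmeticity}

In this subsection and the next, $G$ is adjoint. By Theorem \ref{M:1}, $\Sigma$ is a finite union of open orbits $A/\Gamma$, and each $\Gamma$ is a cocompact lattice in $A$. We write $G_\ell$ for $G_{\Q_\ell}$ if $\ell\neq p$, and for $G_b$ if $\ell=p$.

\begin{Prop}\label{P:arith}
For each such $\Gamma$ there exist an inner form $I$ of $G$, with $I(\R)$ compact, and an identification $I(\Af)=A$ given by inner twistings, such that $\Gamma$ is a subgroup of finite index in $I(\Q)$.
\end{Prop}

\begin{proof}
{\bf Step 1.} Let $\gamma=(j,g^p)\in\Gamma$. Since $\Gamma$ is a cocompact lattice, the conjugacy class of $\gamma$ in $A$ is closed. By the Jacobson--Morozov theorem, the closure of the class of $j$ contains its semisimple part. Hence $j$ is semisimple.

By Proposition \ref{P:fix}, $c(\gamma)$ lies in $\fc(\Af)\cap\fc(F)=\fc(\Q)$. Moreover, it lies in the image in $\fc(\R)$ of the stabilizer of a point of $X$. This image is a compact set that does not depend on $\gamma$.

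{\bf Step 2.} Let $R$ be the $\Q$-span of the functions
$$\Gamma\to\Q,\qquad\gamma\mapsto\phi(c(\gamma\gamma_1)),$$
where $\phi\in\Q[\fc]$ and $\gamma_1\in\Gamma$. For each $\ell$, the space $R\otimes\Q_\ell$ consists of restrictions to $\Gamma$ of regular functions on $G_\ell$. If $\Gamma$ is Zariski dense in $G_\ell$, then $R\otimes\Q_\ell=\cO(G_\ell)$. Indeed, the translates of the irreducible characters span the coordinate ring.

Choose $\ell\neq p$ at which $G$ is quasi-split. The projection of $\Gamma$ to $G(\Q_\ell)$ contains a lattice, so it is Zariski dense by the Borel--Wang theorem \cite[Ch. II, \S4]{Ma}. Hence $R$ is a Hopf algebra. It defines a $\Q$-form $I$ of $G_\ell$, in which $\Gamma\subset I(\Q)$ is Zariski dense.

For any other $\ell$, the ring $R\otimes\Q_\ell$ embeds in the coordinate ring of the Zariski closure of $\Gamma$ in $G_\ell$. So this closure has dimension $\dim G$ and is all of $G_\ell$. We thus obtain isomorphisms $G_\ell\cong I_{\Q_\ell}$ for all $\ell$, compatible with the embeddings of $\Gamma$.

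{\bf Step 3.} These isomorphisms commute with the maps to $\fc$, which are defined over $\Q$. An automorphism of $G$ that acts trivially on $\fc$ is inner. Hence $I$ is an inner form of $G$, and the isomorphisms are inner twistings.

The functions spanning $R$ are regular functions on $G_{\Af^p}$. So $G(\Z_\ell)$ maps into $I(\Z_\ell)$ for almost all $\ell$, and onto it by the maximality of hyperspecial subgroups. Thus $A=I(\Af)$.

By Step 1, every element of $R$ is bounded on $\Gamma$. So $\Gamma$ is relatively compact in $I(\R)$. As it is also Zariski dense, $I(\R)$ is compact. Consequently $I(\Q)$ is discrete in $A$, and the cocompact subgroup $\Gamma$ has finite index in it.
\end{proof}

\subsection{Counting fixed points}

\begin{Prop}\label{P:adj}
Theorem \ref{M:2} holds for adjoint $G$.
\end{Prop}

\begin{proof}
The inner forms attached to the various orbits have the same local classes at all places. By the Hasse principle for adjoint groups \cite[Thm. 6.22]{PlR}, they are isomorphic. Since $I$ is adjoint, the identifications $I(\Af)=A$ differ by conjugation in $A$. We may therefore write $\Sigma=\bigsqcup A/\Gamma_i$, with all the $\Gamma_i$ in one group $I(\Q)$.

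All fibers of the projection $\Sigma\to\Sigma_0:=A/I(\Q)$ have $n:=\sum[I(\Q):\Gamma_i]$ elements. We must show that $n=1$.

Let $\Gamma_0\subset\bigcap\Gamma_i$ be a normal subgroup of $I(\Q)$ of finite index $N$. Choose a maximal torus $T\subset I$ that is elliptic at $p$. Choose a strongly regular $\gamma\in T(\Q)$ that is an $N$-th power in $T(\Q)$. Put $k:=|\ker^1(\Q,T)|$. We count the $T(\Af)$-orbits on the sets of fixed points of $\gamma$.

We will use the following standard fact. Let $\delta$ be a rational element of an inner form with $c(\delta)=c(\gamma)$. Then the inner twistings that send $\gamma$ to $\delta$ all induce the same isomorphism from $T$ onto the centralizer $T_\delta$ of $\delta$, and it is defined over $\Q$.

{\bf Step 1.} A point $aI(\Q)\in\Sigma_0$ is fixed by $\gamma$ exactly when $\delta:=a^{-1}\gamma a$ lies in $I(\Q)$. By the above fact, its stabilizer in $T(\Af)$ is $T(\Q)$, and $\delta$ is an $N$-th power in $I(\Q)$. So $\delta\in\Gamma_0$, and $\gamma$ fixes all $n$ points of $\Sigma$ over $aI(\Q)$.

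The $T(\Af)$-orbits on $\Sigma_0^\gamma$ correspond to the $I(\Q)$-conjugacy classes of such $\delta$. Each $\delta$ is also conjugate to $\gamma$ in $I(\R)$, because this group is compact. So the classes correspond to the kernel of $\ker^1(\Q,T)\to H^1(\Q,I)$. By the Hasse principle there are exactly $k$ of them.

{\bf Step 2.} Choose a cocharacter $\lambda$ of $T_C$ conjugate to $\mu$, and let $m$ and $\kappa$ be as in Lemma \ref{L:cm}. Construction \ref{C:Y} identifies $\Sigma$ with the fiber of $S(C)$ over $y(\kappa\lambda)$. The group $T(\Af)$ acts on it through an embedding into $G(\Af)$. Let $g$ be the image of $\gamma$. The centralizer of $g$ is the image of $T(\Af)$.

A point $[h,a]$ of this fiber is fixed by $g$ exactly when $\delta:=aga^{-1}$ lies in $G(\Q)$ and fixes $h$. Its stabilizer is then $a^{-1}T_\delta(\Q)a=T(\Q)$. The morphism $h$ factors through $T_\delta$, and \ref{E:HT} shows that $\mu_h$ corresponds to $\lambda$ under $T_\delta\cong T$. Thus $h$ is determined by $\delta$, and the $T(\Af)$-orbit of the point is determined by the $G(\Q)$-conjugacy class of $\delta$.

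Let $(\delta_1,h_1)$ and $(\delta_2,h_2)$ be two such pairs. The elements $\delta_i$ are conjugate in $G(\Af)$, and the pairs $(\delta_i,\mu_{h_i})$ are conjugate in $G(\CC)$. After a conjugation in $G(\R)$ we may assume $h_1=h_2$. Then the $\delta_i$ lie in the compact connected centralizer of $h_1$ and are conjugate in its complexification. Hence they are conjugate in $G(\R)$.

So all these $\delta$ are conjugate at every place, and they fall into at most $k$ rational classes. Thus $\Sigma^\gamma$ has at most $k$ orbits.

{\bf Step 3.} The map $\Sigma^\gamma\to\Sigma_0^\gamma$ is $n$-to-one, and all stabilizers on both sides are $T(\Q)$. So $\Sigma^\gamma$ has $nk$ orbits. Hence $nk\leq k$ and $n=1$.
\end{proof}

\subsection{The general case}

We now prove Theorem \ref{M:2} for arbitrary $G$. Fix $m\in M(C)$. Then $\Sigma\subset S(C)$ is the full preimage of $\Sigma_\ad\subset S_\ad(C)$.

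Choose $\sigma\in\Sigma$, with stabilizer $\Gamma\subset A$ and image $\sigma_\ad$. By Proposition \ref{P:adj}, $\Sigma_\ad$ is one orbit, and the stabilizer of $\sigma_\ad$ is $I_\ad(\Q)$ for some identification $I_\ad(\Af)=A_\ad$. Let $I$ be the corresponding inner form of $G$, so that $I(\Af)=A$. Let $\wt\Gamma\subset A$ be the preimage of $I_\ad(\Q)$.

\begin{Emp}\label{E:D}
Let $\partial$ denote the coboundary maps from $G_\ad$ or $I_\ad$ to $H^1(\cdot,Z)$. On adelic points, the kernel of $\partial$ is the image of $G(\Af)$ or of $I(\Af)$.

Put $G_\ad(\Q)^+:=G_\ad(\Q)\cap G_\ad(\R)^0$, and let $Z_{sc}$ be the center of the simply connected cover. By the Hasse principle for simply connected groups \cite[Thm. 6.6]{PlR}, the image of $G_\ad(\Q)^+$ in $H^1(\Q,Z_{sc})$ consists exactly of the classes that are trivial at infinity. The same holds for $I_\ad(\Q)$, as $I_\ad(\R)$ is connected. Therefore
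$$\Delta:=\partial(G_\ad(\Q)^+)=\partial(I_\ad(\Q))\subset H^1(\Q,Z).$$
Let $e$ be the order of the finite group $\Delta\cap\ker^1(\Q,Z)$. Then $[\wt\Gamma:I(\Q)Z(\Af)]=e$.

Write the points of $S_\ad(C)$ as $[h,a]$, with $h$ in a fixed component of $X$. The description in \ref{E:dR} shows that $[h,a]$ comes from $S(C)$ if and only if $\partial a$ is the localization of an element of $\Delta$. In that case its fiber consists of $e$ orbits of $Z(\Af)$, each with stabilizer $\bar Z$.
\end{Emp}

{\bf Step 1.} {\em Every $A$-orbit in $\Sigma$ meets the fiber over $\sigma_\ad$.} Let $\sigma_1\in\Sigma$ have image $a\sigma_\ad$, with $a\in A_\ad$. The group $I_\ad(\Q)$ is dense in $J_\ad$ \cite[Thm. 7.8]{PlR}, and the image of $J$ is open. So, after translating $\sigma_1$ by $J$, we may assume that $a_p=1$.

Then $a$ acts as a Hecke operator, and both $\sigma_\ad$ and $a\sigma_\ad$ come from $S(C)$. By \ref{E:D}, $\partial a$ comes from $\Delta$. Hence $a$ is the product of an element of the image of $A$ and an element of $I_\ad(\Q)$, as required.

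{\bf Step 2.} {\em We have $\Gamma\subset I(\Q)\bar Z$.} The group $\wt\Gamma$ acts on the fiber over $\sigma_\ad$, so $\Gamma Z(\Af)$ has index at most $e$ in $\wt\Gamma$. Hence the image of $\Gamma$ in $I_\ad(\Q)$ is Zariski dense, and $\Gamma$ is generated by its strongly regular elements. Let $\gamma$ be one of them.

Let $\mathcal Z\subset I$ be the fiber over the image of $\gamma$ in $I_\ad(\Q)$. It is a $Z$-torsor over $\Q$. The map $c:\mathcal Z\to\fc$ is a monomorphism. Indeed, an element that conjugates a point of $\mathcal Z$ into $\mathcal Z$ centralizes its image in $I_\ad$, so it lies in the same maximal torus.

By Proposition \ref{P:fix}, $c(\gamma z^{-1})\in\fc(F)$ for some $F$ and some $z\in\bar Z'$. Since $\gamma z^{-1}\in\mathcal Z(\Af\otimes F)$, it follows that $\gamma z^{-1}\in I(F)$. Now apply Lemma \ref{L:inj} a).

{\bf Step 3.} By Step 2,
$$e\geq[\wt\Gamma:\Gamma Z(\Af)]\geq[\wt\Gamma:I(\Q)Z(\Af)]=e .$$
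So $\wt\Gamma$ acts transitively on the fiber over $\sigma_\ad$, and $\Gamma Z(\Af)=I(\Q)Z(\Af)$. Together with Step 1, the first fact shows that $\Sigma$ is a single orbit. Together with the inclusions $\bar Z\subset\Gamma\subset I(\Q)\bar Z$, the second gives $\Gamma=I(\Q)\bar Z$. \qed

\subsection{Descent to $E$}

The Weil group acts on $Y_C$, and hence on $\Sigma=\pi_0(Y_C)$. This action commutes with $A$.

\begin{Maint}\label{M:3}
The group $W_E$ acts trivially on $\Sigma$.
\end{Maint}

\begin{proof}
Let $w\in W_E$, and let $\sigma\in\Sigma$ have stabilizer $I(\Q)\bar Z$. Since $A$ acts transitively, it suffices to show that $w$ fixes $\sigma$.

Choose a strongly regular $\gamma\in I(\Q)$, and let $T\subset G_b$ be the centralizer of $\gamma_p$. Take $F$ and $\lambda'$ as in Lemma \ref{L:avg}. Since $\Sigma\to\Sigma'$ is injective, it suffices to show that $w$ fixes the image $\sigma'$ of $\sigma$.

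Take $m'$ over $x(\lambda')$, and let $\kappa$ be as in Lemma \ref{L:cm}. Let $(s',m')\in\wt S'(C)$ be the point corresponding to $\sigma'$. As in Proposition \ref{P:fix}, we have $s'=[h,a]$ and
$$a(\kappa(\gamma_p),\gamma^p)a^{-1}=\delta z,\qquad\delta\in G'(\Q),\quad\delta h=h,\quad z\in\bar Z' .$$
The element $\delta$ is strongly regular, so $h$ factors through its centralizer $T_\delta$. Comparing $\HT(s')$ with $\HT(m')$, we find that $\mu_h=a_p(\kappa\lambda')a_p^{-1}$. Hence $w$ fixes $\mu_h$.

Now $a\cdot(s',m')=([h,1],a_pm')$. By Lemma \ref{L:rec}, $w$ acts on this point as the diagonal action of an element of $T_\delta(\Q_p)$. So $w$ fixes its image in $Y'$. This image lies in the component $a^p\sigma'$. Therefore $w$ fixes $a^p\sigma'$, and hence $\sigma'$.
\end{proof}

\begin{Emp}\label{E:a}
We can now prove part a) of the Main Theorem. By Theorem \ref{M:3}, the decomposition $Y=\Omega\times\Sigma$ descends to $\breve E$ and respects the Weil descent data. Put $\Gamma:=I(\Q)\bar Z$. Construction \ref{C:Y} and Theorem \ref{M:2} give $\wt S=M\times A/\Gamma$. Therefore
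$$S^b=J\bs(M\times A/\Gamma)=\Gamma\bs[M\times G(\Af^p)],$$
where $(m,a)$ corresponds to $(m,a^{-1}\sigma)$. This identification is $G(\Af)$-equivariant.

Now divide by $K$. We have $\bar Z=Z(\Q)(\bar Z\cap K)$, and $\bar Z\cap K$ acts trivially on $M_{K_p}\times G(\Af^p)/K^p$. So the quotient by $\Gamma$ is the quotient by $I(\Q)$. This proves a), together with its compatibilities.
\end{Emp}

\begin{Rem}
Any two choices of the inner twistings in Theorem \ref{M:2} differ by conjugation by an element of $I_\ad(\Af)$. If $I(\Af)\to I_\ad(\Af)$ is surjective, then the Main Theorem therefore holds for every choice. This applies to adjoint groups and to the groups of unitary similitudes of \cite{Va1}.
\end{Rem}

\section{$P$-adic uniformization of automorphic vector bundles}

\subsection{The standard principal bundle}

We view $(G^c)^{an}\times M_{K_p}$ as the fiber at $\infty$ of the $G^c$-bundle induced by $\cE_b$, with the Weil descent datum of \ref{E:loc}. This datum is twisted by $b$, and it plays the role of the twisting in part c) of the Main Theorem of \cite{Va1}. The group $J$ acts by $j(g,m)=(gj^{-1},jm)$.

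Using $\wt S=M\times\Sigma$ and Lemma \ref{L:iota}, define
$$\Theta:(G^c)^{an}\times M_{K_p}\times G(\Af^p)/K^p\to P_K,\qquad(g,m,a)\mapsto g\cdot\iota(m,a^{-1}\sigma).$$
Since $\iota$ is $J$-equivariant and $I(\Q)$ fixes $\sigma$, the map $\Theta$ is $I(\Q)$-invariant. It is $G^c$-equivariant and lifts the map of part a). Hence it surjects onto $P_K|_{S^b_K}$.

Suppose that two points have the same image under $\Theta$. By a), after a translation by $I(\Q)$, we may assume that their coordinates $(m,a)$ agree. Then their coordinates $g$ agree too, because $P_K$ is a torsor. So $\Theta$ induces the isomorphism c).

The map $\iota$ comes from a canonical identification of the pull-back of $P_K$ with the fiber of $\cE_b$. Hence it commutes with change of level, with the Hecke operators and with the Weil descent data. By Theorem \ref{M:3}, the same is true of $\Theta$. Finally, the sections $m\mapsto\Theta(g,m,a)$ are horizontal, by Lemma \ref{L:iota} a). This proves c).

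\subsection{Automorphic vector bundles}

By definition, $V_K(W)=G^c\bs\varpi^*W$ (see \cite[III]{Mi}). By Lemma \ref{L:iota},
$$\varpi(\Theta(g,m,a))=g\,\GM(m).$$
Therefore the quotient of $\Theta^*\varpi^*W$ by $G^c$ is $\GM^*W\times G(\Af^p)/K^p$. On it, $I(\Q)$ acts through $J\to G^c(\breve\Q_p)$, and the Weil descent datum is the one induced from the fiber of $\cE_b$. Dividing by $I(\Q)$ and using c), we obtain b) with all its compatibilities. The same argument applies, after extension of scalars, to a bundle $W$ defined over a finite extension of $E$. The Main Theorem is proved. \qed

\end{document}
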